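\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\proofname}{\normalfont\textsc{proof}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The optimal constants in the zero estimate for exponential polynomials,
and Gaussian elimination with moving pivots}
\author{Claude}
\date{Autonomous unpublished manuscript}

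\begin{document}
\maketitle

\begin{abstract}
We consider exponential polynomials with $n$ terms and arbitrary complex
frequencies of modulus at most $\Delta$. Tijdeman showed in 1971 that such a
function has at most $3(n-1)+4R\Delta$ zeros in a disk of radius $R$, and
Voorhoeve lowered this to $2(n-1)+\frac{4}{\pi}R\Delta$. We prove the bound
$n-1+R\Delta$, in which both constants are optimal. More generally, the number
of zeros in a compact convex set $K$ is at most $n-1$ plus $1/\pi$ times the
mixed area of $K$ and the convex hull of the conjugate frequencies. This
extends the P\'olya-Szeg\H{o} bound from real to complex frequencies, with no
loss in the constants. The proof eliminates the exponentials in an order that
changes along the boundary of $K$. The same method gives a quantitative
extension of Grace's apolarity theorem.
\end{abstract}

\section{Introduction and statement of results}
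\label{secintro}

\subsection{Zeros of exponential polynomials}

An exponential polynomial is a function of the form
\begin{equation}\label{deff}
  f(z)=\sum_{l=1}^q P_l(z)e^{\lambda_l z},
\end{equation}
where the frequencies $\lambda_1,\ldots,\lambda_q$ are distinct complex numbers
and $P_1,\ldots,P_q$ are nonzero polynomials. We call
$n=\sum_{l=1}^q(1+\deg P_l)$ the \emph{order} of $f$. If we list the
frequencies as $b_1,\ldots,b_n$, repeating $\lambda_l$ exactly $1+\deg P_l$
times, then
\begin{equation}\label{ode}
  (D-b_1)\cdots(D-b_n)f=0,\qquad D=\frac{d}{dz}.
\end{equation}
We write $S$ for the convex hull of the frequencies, and $\Delta$ for the
radius of a closed disk that contains them. The number of zeros of $f$ in a set
$K$, counted with multiplicity, is denoted by $N(f,K)$. Finally, $D_R$ is a
closed disk of radius $R$ with arbitrary center.

Two mechanisms produce zeros. First, \eqref{ode} has a nontrivial solution with
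a zero of multiplicity $n-1$ at any given point. Second, there are strings of
zeros along which two exponentials balance each other. By a classical theorem
of P\'olya \cite{Polya}, see also \cite{Kaz,Levin}, for fixed $f$ and a fixed
center we have
\begin{equation}\label{polyalaw}
  \lim_{R\to\infty}\frac{N(f,D_R)}{R}=\frac{\per S}{2\pi}.
\end{equation}
Here $\per S$ is the perimeter of $S$, which for a segment is twice its length.

We are concerned with upper bounds that hold for every $R$ and do not depend on
the coefficients of $f$. We will show that the number of zeros never exceeds
the sum of the two contributions above.

\subsection{Bounds that do not depend on the coefficients}
\label{subsecearlier}

For \emph{real} frequencies there is a sharp result in the book of P\'olya and
Szeg\H{o} \cite[Part III, Problem 206.2]{PS}. If $K$ is a horizontal strip of
height $y$, then
\begin{equation}\label{boundPS}
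  N(f,K)\leq n-1+\frac{y}{2\pi}\left(\max_j b_j-\min_j b_j\right).
\end{equation}

Bounds for complex frequencies are a basic tool in Gelfond's method for
algebraic independence, see \cite[Chapter 12]{Baker}. Early estimates, such as
those of Dancs and Tur\'an \cite{DT}, depend on the smallest distance between
two frequencies. Tijdeman \cite{Tij} removed this dependence by proving
\begin{equation}\label{boundT}
  N(f,D_R)\leq 3(n-1)+4R\Delta .
\end{equation}
His method combines a growth estimate with Jensen's formula, and it allows one
constant to be lowered at the expense of the other; see also \cite{vdP}.
Voorhoeve \cite{Vo1} found a version of Rolle's theorem for the variation of
the argument, and used it to obtain
\begin{equation}\label{boundV}
  N(f,D_R)\leq 2(n-1)+\frac{4}{\pi}R\Delta .
\end{equation}
Khovanskii and Yakovenko \cite{KY} applied such a Rolle theorem on closed
curves. For compact convex $K$ they proved
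\begin{equation}\label{boundKY}
  N(f,K)\leq n-1+\frac{1}{\pi}\,\ell\,\diam K,
\end{equation}
where $\ell$ is the length of the shortest polygonal path through all the
frequencies. The first term in \eqref{boundKY} is the right one, but $\ell$ can
be as large as a constant times $\Delta\sqrt n$. Related results can be found
in \cite{Wie} and in the survey \cite{NY}.

The two mechanisms show that a bound $c_1(n-1)+c_2R\Delta$ requires $c_1\geq1$
and $c_2\geq 1$. As far as we know, the best values of these constants have
remained undetermined.\footnote{Voorhoeve returned to the variation of the
argument in the report \cite{Vo2}, which we have not been able to consult.}

\subsection{The mixed area bound}

\begin{definition} (Mixed area)
The \emph{mixed area} $V(K,L)$ of two nonempty compact convex sets
$K,L\subset\mathbb C$ is defined by
\[ \area(K+L)=\area K+2V(K,L)+\area L. \]
We write $L^*=\{\bar w\mid w\in L\}$ for the reflection of $L$ in the real
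axis.
\end{definition}

The mixed area is translation invariant, monotone and Minkowski additive in
each argument, and it is continuous in the Hausdorff metric \cite{Schneider}.
Our first main theorem reads as follows.

\begin{theorem}\label{thmmain} (Zeros in a convex set)
Let $f$ be an exponential polynomial of order $n$, and let $S$ be the convex
hull of its frequencies. Then for every nonempty compact convex set
$K\subset\mathbb C$,
\begin{equation}\label{mainbound}
  N(f,K)\leq n-1+\frac{1}{\pi}V(K,S^*).
\end{equation}
\end{theorem}

For a disk we have $2V(D_R,S^*)=R\per S\leq 2\pi R\Delta$, and so we obtain:

\begin{corollary}\label{cordisk} (Zeros in a disk)
For every exponential polynomial $f$ of order $n$ and every disk $D_R$,
\begin{equation}\label{diskbound}
  N(f,D_R)\leq n-1+\frac{\per S}{2\pi}R\leq n-1+R\Delta .
\end{equation}
\end{corollary}

By \eqref{polyalaw}, the first inequality in \eqref{diskbound} has the correct
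slope for each individual $f$.

Theorem \ref{thmmain} contains all four bounds of Section \ref{subsecearlier}.
This is clear for \eqref{boundT} and \eqref{boundV}. If $K$ is a rectangle with
horizontal side $x$ and vertical side $y$, then \eqref{mainbound} becomes
\begin{equation}\label{rectbound}
  N(f,K)\leq n-1+\frac{y}{2\pi}\max_{i,j}\Re(b_i-b_j)
                +\frac{x}{2\pi}\max_{i,j}\Im(b_i-b_j),
\end{equation}
which for real frequencies is \eqref{boundPS}. Finally, $S$ lies in a translate
of the Minkowski sum of the edges of any path through the frequencies. Hence
$2V(K,S^*)\leq\ell\diam K$, and \eqref{boundKY} follows with $1/(2\pi)$ in
place of $1/\pi$.

\begin{proposition}\label{propsharp} (Optimality of the constants)
\begin{enumerate}
\item[\rm (a)] Suppose that $N(f,D_R)\leq \alpha(n)+cR\Delta$ for all
exponential polynomials and all disks, where $\alpha$ is a function of the
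order and $c$ is a constant. Then $\alpha(n)\geq n-1$ for all $n$, and
$c\geq1$.
\item[\rm (b)] For all integers $n\geq2$ and $m\geq n-1$, there are an
exponential polynomial of order $n$ and a rectangle $K$ with $V(K,S^*)=\pi m$
for which equality holds in \eqref{mainbound}.
\end{enumerate}
\end{proposition}

\subsection{Gaussian elimination with moving pivots}
\label{subsecidea}

The operator $D-b_j$ eliminates the exponential $e^{b_jz}$ from $f$. The proofs
of \eqref{boundV} and \eqref{boundKY} apply these operators one after another,
and follow the variation of the argument along a curve. The cost of a step is
governed by the difference between the speeds at which the arguments of two
consecutive exponentials turn. On a straight segment one can sort the
frequencies by speed, and then the costs telescope. This is Voorhoeve's
argument, and it loses a boundary term $\pi(n-1)$ on each side of a polygon. On
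a closed curve there are no boundary terms. However, no single ordering is
sorted along the whole curve, and this is the origin of $\ell$ in
\eqref{boundKY}.

We avoid both losses with an idea that has a parallel in the work of Delvaux and Kuijlaars
\cite[Section 2.2]{DK} on non-intersecting Brownian motions. The jump matrix of
their Riemann-Hilbert problem contains several competing exponentials. They
perform a Gaussian elimination with different pivots in different parts of the
plane, a step related to the global opening of lenses in \cite{ABK}. The change
of pivot creates elementary triangular jump matrices on auxiliary contours.
These contours are placed where a sign condition makes the new jumps harmless.

In the same spirit, we let the order of elimination depend on the point of
$\partial K$, so that it is sorted everywhere. The order changes $n(n-1)$ times
around the curve, and each change creates an elementary triangular jump. In
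\cite{DK} the new jumps are harmless because they are exponentially small. We
have no large parameter, and we use positivity instead. The convexity of $K$
forces every jump to act as a translation in the \emph{positive} real direction
(Lemma \ref{lemjumps}). Such a jump can only decrease the sum of angles that
controls the number of zeros, and so the changes of pivot cost nothing.

\subsection{Sums of powers of linear functions}

If $D-b_j$ is replaced by a polar derivative, the method applies to sums of
powers. This gives our second main theorem.

\begin{theorem}\label{thmpowers} (Zeros of sums of powers)
Let $n\geq2$, let $d>n-2$ be real, and let $|b_j|\leq1$ for $j=1,\ldots,n$.
Suppose that
\begin{equation}\label{defpowers}
  f(z)=\sum_{j=1}^n c_j(1+b_jz)^d,\qquad |z|<1,
\end{equation}
defined with principal branches, is not identically zero. Then for $0<r<1$,
\begin{equation}\label{powerbound}
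  N(f,\{|z|\leq r\})\leq n-1+(d-n+2)\frac{r}{1+r}.
\end{equation}
The factor $r/(1+r)$ cannot be replaced by a smaller number that depends only
on $r$.
\end{theorem}

\begin{remark} (Grace's theorem)
Let $d=n$ and let the $b_j$ be distinct. Then \eqref{defpowers} is the general
polynomial of degree at most $n$ that is apolar to $\prod_j(1+b_jz)$. The
right-hand side of \eqref{powerbound} is less than $n$, so $f$ has at most
$n-1$ zeros in the open unit disk. This is Grace's apolarity theorem \cite{RS}
for the circular region $|z|\geq1$, with $\infty$ included. Theorem
\ref{thmpowers} extends it to the case where the two degrees differ.
\end{remark}

\subsection{Some consequences}

The first consequence is a growth estimate for the geometric means
\[ M_0(f,R)=\exp\left(\frac1{2\pi}\int_0^{2\pi}\log|f(Re^{i\theta})|\,d\theta\right). \]

\begin{corollary}\label{corgrowth} (Growth of geometric means)
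For an exponential polynomial $f$ of order $n$ and $0<r<R$,
\[ M_0(f,R)\leq\left(\frac Rr\right)^{n-1}e^{\Delta(R-r)}M_0(f,r). \]
\end{corollary}

The same inequality for the maximum modulus is false, even with
$\Delta=\max_j|b_j|$. To see this, take $f(z)=(z-1)e^{\Delta z}$, $r=1$, $R=2$,
and let $\Delta\to\infty$.

The second consequence concerns the matrix $(e^{a_ib_j})$. Up to row and column
factors, this is the Karlin-McGregor matrix \cite{KMcG} of Brownian motions
with starting points $a_i$ and ending points $b_j$. For distinct real points
all its minors are nonzero. For complex points we have the following
substitute.

\begin{corollary}\label{corrank} (Complex starting and ending points)
Let $K$ and $S$ be the convex hulls of the complex numbers $a_1,\ldots,a_m$ and
$b_1,\ldots,b_n$, respectively, and put $V=V(K,S^*)$.
\begin{enumerate}
\item[\rm (a)] If the $a_i$ are distinct and the $b_j$ are distinct, then the
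matrix $(e^{a_ib_j})$ has rank at least $\min(n,m-V/\pi)$.
\item[\rm (b)] If $m=n$ and $V<\pi$, then the Harish-Chandra-Itzykson-Zuber
integral
\begin{equation}\label{hciz}
  \int_{U(n)}e^{\Tr(AUBU^{-1})}\,dU,\qquad A=\diag(a_i),\quad B=\diag(b_j),
\end{equation}
is not zero.
\end{enumerate}
\end{corollary}

The constant $\pi$ in (b) cannot be increased, as is seen from $n=2$,
$(a_1,a_2)=(0,2\pi i)$ and $(b_1,b_2)=(0,1)$.

\begin{remark} (The case where $n$ is much larger than $R\Delta$)
Novak's theorem \cite{Novak} on the complex asymptotics of \eqref{hciz} implies
that $N(f,D_R)\leq n-1$ if $R\Delta\leq\varepsilon n$, for a small unspecified
$\varepsilon>0$. Together with \eqref{boundV} this gives a bound $n-1+CR\Delta$
with an unspecified constant $C$. It also shows that \eqref{diskbound} is not
attained for every pair $(n,R\Delta)$. We determine the best bound that is
linear in $n$ and $R\Delta$, and not the exact maximum for each pair.
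\end{remark}

The third consequence is a bound in several variables. We write
$\langle\lambda,z\rangle=\sum_k\lambda_kz_k$, and $\mu$ denotes the uniform
probability measure on the unit sphere of $\mathbb C^m$.

\begin{corollary}\label{corseveral} (Several variables)
Let $f(z)=\sum_{l=1}^qP_l(z)e^{\langle\lambda_l,z\rangle}$ be a nonzero
exponential polynomial on $\mathbb C^m$, and let $n=\sum_l(1+\deg P_l)$. Let
$Z$ be its zero set, counted with multiplicity. Then for every open ball $B_R$
of radius $R$,
\begin{equation}\label{severalbound}
  \frac{(m-1)!}{\pi^{m-1}R^{2m-2}}\vol_{2m-2}(Z\cap B_R)
  \leq n-1+R\int\max_l\Re\langle\lambda_l,\zeta\rangle\,d\mu(\zeta).
\end{equation}
\end{corollary}

\subsection{Outline of the paper}

Section \ref{secangles} contains an inequality for functions with jumps on a
circle, which serves for both main theorems. In Section \ref{secexp} we carry
out the elimination for exponential polynomials and prove Theorem
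\ref{thmmain}. Section \ref{secpowers} does the same for sums of powers and
proves Theorem \ref{thmpowers}. Proposition \ref{propsharp} and Corollaries
\ref{corgrowth}, \ref{corrank} and \ref{corseveral} are proved in Section
\ref{secrest}.

\section{An inequality for functions with jumps}
\label{secangles}

A dot will denote the derivative with respect to a real variable $\theta$. The
subscripts $-$ and $+$ denote limits from smaller and from larger values of
$\theta$, respectively.

\subsection{Preliminaries on angles}

For $w\in\mathbb C\setminus\{0\}$, let $\omega(w)\in[0,\pi]$ be the absolute
value of the principal argument of $w$. It is the distance from $w/|w|$ to $1$
along the unit circle.

\begin{lemma}\label{lemangles} (Properties of $\omega$)
\begin{enumerate}
\item[\rm (a)] We have $\omega(uw)\leq\omega(u)+\omega(w)$.
\item[\rm (b)] If $\lambda>0$, and both $w$ and $w+\lambda$ are nonzero, then
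\[ \omega(w)=\omega(w+\lambda)+\omega\left(\frac{w}{w+\lambda}\right). \]
\item[\rm (c)] If $w(\theta)$ is a nonvanishing $C^1$ function on a compact
interval, then $\omega(w(\theta))$ is Lipschitz continuous, and almost
everywhere
\[ \frac{d}{d\theta}\,\omega(w)=\sgn(\Im w)\,\Im\frac{\dot w}{w},
   \qquad\text{where }\sgn 0=0. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the triangle inequality on the unit circle.

(b) If $\Im w>0$, then $0<\arg(w+\lambda)<\arg w<\pi$, and the identity
follows. The case $\Im w<0$ follows by conjugation. If $w$ and $w+\lambda$ are
real with the same sign, the last term is zero and the other two are equal. If
$w<0<w+\lambda$, the identity reads $\pi=0+\pi$.

(c) Write $w=|w|e^{i\varphi}$ with $\varphi$ of class $C^1$, so that
$\dot\varphi=\Im(\dot w/w)$. Then $\omega(w)$ is the distance from $\varphi$ to
$2\pi\mathbb Z$. This gives the Lipschitz property, and it gives the formula at
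the points where $\Im w\neq0$. At a point where $\Im w=0$, the function
$\omega(w)$ takes one of its extreme values $0$ and $\pi$. Its derivative at
such an interior point is zero whenever it exists.
\end{proof}

\subsection{The main inequality}

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\Theta\subset\mathbb T$ be a
nonempty finite set. Let $n\geq2$, and let $w_2,\ldots,w_n$ be complex valued
functions on $\mathbb T\setminus\Theta$. We assume that on each arc of
$\mathbb T\setminus\Theta$ they extend to nonvanishing $C^1$ functions on the
closed arc. We put $w_1=0$, and we consider the following two conditions.

\begin{itemize}
\item[(1)] For $k=2,\ldots,n$ we have on $\mathbb T\setminus\Theta$ that
\begin{equation}\label{cond1}
  \Im\frac{\dot w_k}{w_k}=g_k+\Im w_{k-1}-\Im w_k,\qquad\text{with } g_k\geq0.
\end{equation}
\item[(2)] At each point of $\Theta$ there is an index $k\in\{2,\ldots,n\}$
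such that
\begin{equation}\label{cond2}
  w_{k,+}-w_{k,-}\in(0,\infty),\qquad w_{k-1,+}\,w_{k,+}=w_{k-1,-}\,w_{k,-},
\end{equation}
and $w_{l,+}=w_{l,-}$ for all $l\notin\{k-1,k\}$.
\end{itemize}

\begin{proposition}\label{propineq}
If conditions {\rm (1)} and {\rm (2)} hold, then
\begin{equation}\label{mainineq}
  \int_0^{2\pi}|\Im w_n|\,d\theta\leq\sum_{k=2}^n\int_0^{2\pi}g_k\,d\theta .
\end{equation}
\end{proposition}

\begin{proof}
Consider the sum of angles
\begin{equation}\label{defPhi}
  \Phi=\sum_{k=2}^n\omega(w_k).
\end{equation}
By Lemma \ref{lemangles}(c) and \eqref{cond1}, we have almost everywhere
\[ \frac{d}{d\theta}\,\omega(w_k)
   =\sgn(\Im w_k)\,(g_k+\Im w_{k-1})-|\Im w_k|
   \leq g_k+|\Im w_{k-1}|-|\Im w_k| . \]
We sum over $k$ and use $w_1=0$ to find
\begin{equation}\label{Phidot}
  \dot\Phi\leq\sum_{k=2}^n g_k-|\Im w_n| .
\end{equation}

Next we show that $\Phi_+\leq\Phi_-$ at each point of $\Theta$. Let $k$ be as
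in condition (2). Lemma \ref{lemangles}(b) gives
\begin{equation}\label{drop}
  \omega(w_{k,-})-\omega(w_{k,+})=\omega\left(\frac{w_{k,-}}{w_{k,+}}\right)\geq0 .
\end{equation}
If $k=2$, no other term of \eqref{defPhi} jumps, and we are done. If $k\geq3$,
the only other term that can jump is $\omega(w_{k-1})$. By \eqref{cond2} and
Lemma \ref{lemangles}(a),
\[ \omega(w_{k-1,+})=\omega\left(w_{k-1,-}\frac{w_{k,-}}{w_{k,+}}\right)
   \leq\omega(w_{k-1,-})+\omega\left(\frac{w_{k,-}}{w_{k,+}}\right). \]
Together with \eqref{drop} this gives $\Phi_+\leq\Phi_-$.

The function $\Phi$ is Lipschitz on each arc, and its total change around
$\mathbb T$ is zero. Therefore
\[ \int_0^{2\pi}\dot\Phi\,d\theta=\sum_{\Theta}(\Phi_--\Phi_+)\geq0 , \]
and \eqref{mainineq} follows by integrating \eqref{Phidot}.
\end{proof}

\begin{remark} (Relation to known arguments)
The inequality \eqref{Phidot} is the complex Rolle theorem of \cite{Vo1,KY} in
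differential form. For real $w_k$, the number $\Phi/\pi$ counts sign changes as
in the Budan-Fourier rule. The estimate for the jumps is a complex form of the
classical fact that a positive bidiagonal matrix does not increase the number
of sign changes \cite{Karlin}.
\end{remark}

\section{Gaussian elimination in the case of exponential polynomials}
\label{secexp}

In this section we prove Theorem \ref{thmmain}. An exponential polynomial of
order one has no zeros, so we assume $n\geq2$.

\subsection{Reduction to general position}

We recall some facts on plane convex sets \cite{Schneider}. The support
function of $K$ is $h_K(\theta)=\max_{w\in K}\Re(we^{-i\theta})$, and
$h_K+\ddot h_K$ is a nonnegative measure. Suppose that $h_K$ is smooth and that
$\rho=h_K+\ddot h_K$ is strictly positive. Then $\partial K$ has the
counterclockwise parametrization
\begin{equation}\label{param}
  z(\theta)=(h_K+i\dot h_K)e^{i\theta},\qquad
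  \dot z=i\rho\,e^{i\theta},\qquad \Im\frac{\ddot z}{\dot z}=1,
\end{equation}
and for every nonempty compact convex set $L$,
\begin{equation}\label{mixedformula}
  2V(K,L)=\int_0^{2\pi}h_L(\theta)\rho(\theta)\,d\theta .
\end{equation}

For a subset $I\subset\{1,\ldots,n\}$, let $f_I$ be the result of eliminating
the exponentials whose index is not in $I$:
\begin{equation}\label{deffI}
  f_I=\prod_{l\notin I}(D-b_l)\,f .
\end{equation}
Thus $f_{\{1,\ldots,n\}}=f$ and $f_\emptyset=0$. The operators commute, and so
\begin{equation}\label{elimination}
  (D-b_j)f_I=f_{I\setminus\{j\}},\qquad j\in I .
\end{equation}

\begin{lemma}\label{lemgeneric} (General position)
It suffices to prove Theorem \ref{thmmain} under the following assumptions.
\begin{enumerate}
\item[\rm (a)] The function $h_K$ is smooth and $\rho>0$.
\item[\rm (b)] We have $f(z)=\sum_{j=1}^nc_je^{b_jz}$ with nonzero $c_j$ and
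distinct $b_j$, and the differences $b_i-b_j$ and $b_k-b_l$ are not parallel
for any two different pairs $\{i,j\}$ and $\{k,l\}$.
\item[\rm (c)] No $f_I$ with $I\neq\emptyset$ has a zero on $\partial K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ and $K$ be arbitrary. By mollifying $h_K$ and adding a small positive
constant, we obtain a convex set $K_0$ that satisfies (a), contains $K$ in its
interior, and is as close to $K$ as we wish.

The $n$-tuples of frequencies that violate (b) form a finite union of proper
real algebraic subsets of $\mathbb C^n$. Choose
$(\tilde b_1,\ldots,\tilde b_n)$ outside this union. Let $\tilde f$ be the
solution of $\prod_j(D-\tilde b_j)\tilde f=0$ with the same initial data at $0$
as $f$. Then $\tilde f\to f$ locally uniformly as $\tilde b_j\to b_j$. The
function $\tilde f$ is a linear combination of the $e^{\tilde b_jz}$, and after
a further small change all its coefficients are nonzero. If these changes are
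small enough, then Hurwitz's theorem gives $N(\tilde f,K_0)\geq N(f,K)$.

For $j\in I$, the coefficient of $e^{\tilde b_jz}$ in $\tilde f_I$ is
$\tilde c_j\prod_{l\notin I}(\tilde b_j-\tilde b_l)\neq0$. So each $\tilde f_I$
with $I\neq\emptyset$ has only finitely many zeros in a bounded set. The convex
sets $K_t$ with support functions $h_{K_0}+t$, $t>0$, satisfy (a), contain
$K_0$, and have pairwise disjoint boundaries. Hence (c) holds for $\tilde f$
and $K_t$ for all but finitely many $t\in(0,1)$.

If the theorem holds for $\tilde f$ and $K_t$, then
$N(f,K)\leq n-1+V(K_t,\tilde S^*)/\pi$, where $\tilde S$ is the convex hull of
the $\tilde b_j$. Now \eqref{mainbound} follows from the continuity of the
mixed area.
\end{proof}

For the rest of this section we assume (a), (b) and (c).

\subsection{Choice of the pivots}
\label{subsecpivots}

The logarithmic derivative of $e^{b_jz}$ along $\partial K$ is
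\begin{equation}\label{defbeta}
  \beta_j(\theta)=b_j\dot z(\theta),\qquad\text{with}\quad
  \Im\beta_j=\rho\,\Re(b_je^{i\theta}).
\end{equation}
Let $\Theta$ be the set of $\theta\in\mathbb T$ at which
$\Im\beta_i=\Im\beta_j$ for some $i\neq j$. Each pair $\{i,j\}$ contributes two
points to $\Theta$. By assumption (b), different pairs contribute different
points.

For $\theta\notin\Theta$, let $\sigma=\sigma_\theta$ be the permutation that
sorts the numbers $\Im\beta_j$ in decreasing order. We put
\begin{equation}\label{defvk}
  v_k=\Im\beta_{\sigma(k)},\qquad I_k=\{\sigma(1),\ldots,\sigma(k)\},
\end{equation}
so that $v_1>v_2>\cdots>v_n$. The permutation $\sigma$ is constant on each arc
of $\mathbb T\setminus\Theta$. The next lemma describes how it changes. It is
here that we use the convexity of $K$ in an essential way.

\begin{lemma}\label{lemswitch} (Change of pivot)
At each point of $\Theta$, the permutations $\sigma_-$ and $\sigma_+$ differ by
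an interchange of two adjacent positions $k-1$ and $k$. If $i=\sigma_-(k)$ and
$j=\sigma_+(k)$, then at that point
\begin{equation}\label{sign}
  \beta_i-\beta_j\in(0,\infty).
\end{equation}
\end{lemma}

\begin{proof}
For $i\neq j$, the function $\phi=\beta_i-\beta_j=(b_i-b_j)\dot z$ does not
vanish, and by \eqref{param} it satisfies
\begin{equation}\label{rotation}
  \Im\frac{\dot\phi}{\phi}>0 .
\end{equation}
At a point where $\phi$ is real we have $\Im\dot\phi=\phi\,\Im(\dot\phi/\phi)$.
So $\Im\phi$ changes sign there, and it passes from negative to positive
exactly when $\phi>0$.

At a point of $\Theta$ exactly two of the numbers $\Im\beta_l$ coincide. They
therefore occupy adjacent positions $k-1$ and $k$. By the sign change they are
interchanged, while all other positions stay the same. With $i$ and $j$ as in
the statement, we have $\Im\beta_i<\Im\beta_j$ just before the point, and
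$\Im\beta_i>\Im\beta_j$ just after it. This gives \eqref{sign}.
\end{proof}

\subsection{First transformation: Elimination of the exponentials}

At the point $z(\theta)$ we eliminate the exponentials in the order
$\sigma(n),\sigma(n-1),\ldots,\sigma(1)$. This produces the functions
\begin{equation}\label{defFk}
  F_k(\theta)=f_{I_k}(z(\theta)),\qquad k=1,\ldots,n,\qquad F_0=0 .
\end{equation}
By assumption (c), $F_1,\ldots,F_n$ are smooth and nonvanishing on each closed
arc. From \eqref{elimination} we obtain the bidiagonal system
\begin{equation}\label{bidiagonal}
  \dot F_k=\beta_{\sigma(k)}F_k+\dot z\,F_{k-1},\qquad k=1,\ldots,n .
\end{equation}

At a point of $\Theta$, let $k$, $i$, $j$ be as in Lemma \ref{lemswitch}. The
set $I_{k-1}$ changes from $I_k\setminus\{i\}$ to $I_k\setminus\{j\}$, and the
other sets $I_l$ do not change. By \eqref{elimination}, the vector
$(F_1,\ldots,F_n)$ has the elementary triangular jump
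\begin{equation}\label{jumpF}
  F_{k-1,+}=F_{k-1,-}+(b_i-b_j)F_k,\qquad
  F_{l,+}=F_{l,-}\quad\text{for } l\neq k-1 .
\end{equation}

\subsection{Second transformation: Quotients}

We now define
\begin{equation}\label{defwk}
  w_k=\dot z\,\frac{F_{k-1}}{F_k}=\frac{\dot F_k}{F_k}-\beta_{\sigma(k)},
  \qquad k=1,\ldots,n,
\end{equation}
where the second equality is \eqref{bidiagonal}. Then $w_1=0$, and
$w_2,\ldots,w_n$ are smooth and nonvanishing on each closed arc.

\begin{lemma}\label{lemjumps}
The functions \eqref{defwk} satisfy conditions {\rm (1)} and {\rm (2)} of
Section \ref{secangles}, with
\begin{equation}\label{defgk}
  g_k=1+v_{k-1}-v_k .
\end{equation}
\end{lemma}

\begin{proof}
The second expression in \eqref{defwk} gives
\begin{equation}\label{argF}
  \Im\frac{\dot F_k}{F_k}=\Im w_k+v_k,\qquad k=1,\ldots,n .
\end{equation}
For $k\geq2$ we take the logarithmic derivative of the first expression. By
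\eqref{param} and \eqref{argF},
\[ \Im\frac{\dot w_k}{w_k}=1+(\Im w_{k-1}+v_{k-1})-(\Im w_k+v_k). \]
This is \eqref{cond1}, and $g_k>0$ because $v_{k-1}>v_k$.

At a point of $\Theta$ we use \eqref{jumpF}. The function $F_{k-1}$ enters only
in $w_{k-1}$ and $w_k$. It cancels from the product
$w_{k-1}w_k=\dot z^2F_{k-2}/F_k$, which therefore has no jump. Finally,
\[ w_{k,+}-w_{k,-}=\dot z\,(b_i-b_j)=\beta_i-\beta_j, \]
and this is positive by \eqref{sign}.
\end{proof}

\subsection{Proof of Theorem \ref{thmmain}}

Since $F_n(\theta)=f(z(\theta))$, the argument principle and \eqref{argF} give
\[ 2\pi N(f,K)=\int_0^{2\pi}(\Im w_n+v_n)\,d\theta . \]
By Lemma \ref{lemjumps} we may apply Proposition \ref{propineq}. The sum of the
functions \eqref{defgk} telescopes, and we find
\[ \int_0^{2\pi}|\Im w_n|\,d\theta\leq2\pi(n-1)+\int_0^{2\pi}(v_1-v_n)\,d\theta . \]
It follows that
\[ 2\pi N(f,K)\leq2\pi(n-1)+\int_0^{2\pi}v_1\,d\theta . \]
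By \eqref{defbeta} we have
$v_1=\rho\max_j\Re(b_je^{i\theta})=\rho\,h_{S^*}$. So by \eqref{mixedformula}
the last integral equals $2V(K,S^*)$. In view of Lemma \ref{lemgeneric}, this
proves Theorem \ref{thmmain}. \qed

\section{Gaussian elimination in the case of sums of powers}
\label{secpowers}

In this section $f$ is given by \eqref{defpowers}, and the curve is the circle
$z(\theta)=re^{i\theta}$. We put $d_k=d-n+k$, so that $d_k>0$ for $k\geq2$.

\subsection{Modifications in the choice of $f_I$ and $\beta_j$}

For a set $I$ with $k$ elements we replace \eqref{deffI} by
\[ f_I(z)=\sum_{j\in I}c_j\prod_{l\notin I}(b_j-b_l)\,(1+b_jz)^{d_k}. \]
Again $f_{\{1,\ldots,n\}}=f$ and $f_\emptyset=0$. The identity
\[ \bigl((1+bz)D-sb\bigr)(1+b'z)^s=s(b'-b)(1+b'z)^{s-1} \]
shows that \eqref{elimination} is replaced by
\begin{equation}\label{elimination2}
  \bigl((1+b_jz)D-d_kb_j\bigr)f_I=d_kf_{I\setminus\{j\}},\qquad j\in I .
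\end{equation}

In place of \eqref{defbeta} we use the logarithmic derivative of $1+b_jz$ along
the circle,
\[ \beta_j=\frac{ib_jz}{1+b_jz}. \]
The map $\zeta\mapsto\zeta/(1+\zeta)$ sends $|\zeta|\leq r$ onto the disk with
diameter $[-r/(1-r),r/(1+r)]$. Moreover, $1+b_jz$ has no zeros in $|z|\leq r$.
Hence
\begin{equation}\label{betabounds}
  \Im\beta_j\leq\frac{r}{1+r}<\frac12,\qquad
  \int_0^{2\pi}\Im\beta_j\,d\theta=0 .
\end{equation}
If $b_i\neq b_j$, then the function
\[ \phi=\beta_i-\beta_j=\frac{(b_i-b_j)\,\dot z}{(1+b_iz)(1+b_jz)} \]
does not vanish, and $\Im(\dot\phi/\phi)=1-\Im\beta_i-\Im\beta_j>0$. Thus
\eqref{rotation} remains valid. The argument of $\phi$ increases by $2\pi$
around the circle, so $\phi$ is real at exactly two points.

\begin{lemma}\label{lemgeneric2} (General position)
It suffices to prove \eqref{powerbound} under the following assumptions.
\begin{enumerate}
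\item[\rm (a)] The $c_j$ are nonzero and the $b_j$ are distinct.
\item[\rm (b)] For each $\theta$, the equality $\Im\beta_i=\Im\beta_j$ holds
for at most one pair $\{i,j\}$.
\item[\rm (c)] No $f_I$ with $I\neq\emptyset$ has a zero on $|z|=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $r'\in(r,1)$, and consider the circle of radius $r'$. Let
$b=(b_1,\ldots,b_n)$ range over the open unit polydisk. For fixed $\theta$,
each $\beta_j$ is a M\"obius function of $b_j$, so
$b\mapsto(\Im\beta_1,\ldots,\Im\beta_n)$ is a submersion. For two different
pairs, the points $(\theta,b)$ at which both equalities in (b) hold therefore
form a manifold of real dimension $2n-1$. Its projection to the polydisk has
measure zero.

So an arbitrarily small change of the $b_j$ and $c_j$ achieves (a) and (b) for
the radius $r'$. By Hurwitz's theorem, the new function has at least
$N(f,\{|z|\leq r\})$ zeros in $|z|<r'$.

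By (a), $f_I$ is not identically zero if $I$ has one element. The same then
follows for every nonempty $I$ by induction, using \eqref{elimination2} and
$d_k>0$. By the compactness of $\mathbb T$, property (b) persists if $r'$ is
slightly increased, and in this way we also achieve (c). We now apply
\eqref{powerbound} to the new function and the new radius, and let $r'\to r$.
\end{proof}

Under these assumptions we define $\Theta$, $\sigma$, $v_k$ and $I_k$ as in
Section \ref{subsecpivots}. The proof of Lemma \ref{lemswitch} used only
\eqref{rotation} and the fact that a single pair coincides at each point of
$\Theta$. Hence that lemma holds here as well.

\subsection{Transformations}

We define $F_k$ by \eqref{defFk}, and we put
\begin{equation}\label{defwk2}
  w_k=\frac{d_k\,\dot z}{1+b_{\sigma(k)}z}\,\frac{F_{k-1}}{F_k}
     =\frac{\dot F_k}{F_k}-d_k\beta_{\sigma(k)},\qquad k=1,\ldots,n,
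\end{equation}
where the second equality is \eqref{elimination2}. As before $w_1=0$, and
$w_2,\ldots,w_n$ are smooth and nonvanishing on each closed arc.

\begin{lemma}\label{lemjumps2}
The functions \eqref{defwk2} satisfy conditions {\rm (1)} and {\rm (2)} of
Section \ref{secangles}, with
\begin{equation}\label{defgk2}
  g_k=1-v_k+d_{k-1}v_{k-1}-d_kv_k .
\end{equation}
\end{lemma}

\begin{proof}
We now have $\Im(\dot F_k/F_k)=\Im w_k+d_kv_k$. For $k\geq 2$, the logarithmic
derivative of the first expression in \eqref{defwk2} gives
\[ \Im\frac{\dot w_k}{w_k}
   =1-v_k+(\Im w_{k-1}+d_{k-1}v_{k-1})-(\Im w_k+d_kv_k). \]
This is the equation in \eqref{cond1}. Since $d_{k-1}=d_k-1$, we can write
\[ g_k=(1-v_{k-1}-v_k)+d_k(v_{k-1}-v_k), \]
which is positive by \eqref{betabounds} and the ordering of the $v_k$.

At a point of $\Theta$, let $k$, $i$, $j$ be as in Lemma \ref{lemswitch}. The
second expression in \eqref{defwk2} shows that $w_l$ depends only on $I_l$ and
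$\sigma(l)$. So $w_l$ has no jump for $l\notin\{k-1,k\}$. The set $I_k$ does
not change either, and therefore
\[ w_{k,+}-w_{k,-}=d_k(\beta_i-\beta_j)>0 . \]
Finally, on both sides of the point we have
\[ w_{k-1}w_k=\frac{d_{k-1}d_k\,\dot z^2}{(1+b_iz)(1+b_jz)}\,\frac{F_{k-2}}{F_k}, \]
and this has no jump.
\end{proof}

\subsection{Proof of Theorem \ref{thmpowers}}

By the argument principle, Proposition \ref{propineq} and \eqref{defgk2},
\begin{align*}
  2\pi N(f,\{|z|\leq r\})&=\int_0^{2\pi}(\Im w_n+d_nv_n)\,d\theta
   \leq\int_0^{2\pi}\Bigl(\sum_{k=2}^ng_k+d_nv_n\Bigr)d\theta\\
  &=2\pi(n-1)+\int_0^{2\pi}\Bigl((d_1+1)v_1-\sum_{k=1}^nv_k\Bigr)d\theta .
\end{align*}
By \eqref{betabounds}, the function $\sum_kv_k=\sum_j\Im\beta_j$ has integral
zero, and $v_1\leq r/(1+r)$. Since $d_1+1=d-n+2>0$, we obtain
\eqref{powerbound}.

It remains to show that the factor $r/(1+r)$ is optimal. Let the $b_j$ be the
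$n$th roots of unity, let $c_j=1$, and let $d\to\infty$ through the integers.
The subharmonic functions $d^{-1}\log|f|$ are uniformly bounded above in the
unit disk. Outside $n$ rays they converge to
\[ u_n(z)=\max_j\log|1+b_jz| . \]
A sequence of subharmonic functions that is bounded above, and has a finite
limit almost everywhere, converges in $L^1_{\rm loc}$; this follows from
\cite[Theorem 4.1.9]{Hor}. Hence the zero counting measures, divided by $d$,
converge weakly to the Riesz measure $\nu_n$ of $u_n$, and so
\[ \liminf_{d\to\infty}\frac1d\,N(f,\{|z|\leq r\})\geq\nu_n(\{|z|<r\}). \]
As $n\to\infty$, the functions $u_n$ converge uniformly to $\log(1+|z|)$. The
Riesz measure of this function has mass $r/(1+r)$ in $|z|<r$. Thus
$\liminf_{n}\nu_n(\{|z|<r\})\geq r/(1+r)$, which completes the proof. \qed

\section{Proofs of Proposition \ref{propsharp} and Corollaries
\ref{corgrowth}, \ref{corrank} and \ref{corseveral}}
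\label{secrest}

\subsection{Proof of Proposition \ref{propsharp}}

(a) The function $z^{n-1}$ has order $n$ and $\Delta=0$, so
$\alpha(n)\geq n-1$. Next take $f(z)=\sum_je^{b_jz}$, where the $b_j$ are the
$n$th roots of unity. Then $\Delta=1$ and $\per S=2n\sin(\pi/n)$. Letting
$R\to\infty$ and using \eqref{polyalaw}, we find
$c\geq\frac n\pi\sin\frac\pi n$. This holds for all $n$, so $c\geq1$.

(b) Choose integers $0=b_1<b_2<\cdots<b_n=m$, and let
\[ f(z)=\sum_{j=1}^n\frac{e^{b_jz}}{\prod_{l\neq j}(b_j-b_l)} . \]
This is the divided difference of $b\mapsto e^{bz}$ at $b_1,\ldots,b_n$. It
therefore has a zero of multiplicity $n-1$ at $0$, and by periodicity also at
$2\pi i$. We have $f(z)=p(e^z)$, where $p$ has degree $m$ and $p(0)\neq0$. So
$f$ has exactly $m$ zeros with $0\leq\Im z<2\pi$. For large $x$, the rectangle
\[ K=\{z\mid|\Re z|\leq x,\ 0\leq\Im z\leq2\pi\} \]
thus contains at least $m+n-1$ zeros. Since $S=[0,m]$, we have
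$V(K,S^*)=\pi m$, and equality holds in \eqref{mainbound}. \qed

\subsection{Proof of Corollary \ref{corgrowth}}

By Jensen's formula and \eqref{diskbound},
\[ \log\frac{M_0(f,R)}{M_0(f,r)}=\int_r^RN(f,\{|z|\leq t\})\,\frac{dt}{t}
   \leq(n-1)\log\frac Rr+\Delta(R-r), \]
as claimed. \qed

\subsection{Proof of Corollary \ref{corrank}}

By the monotonicity of the mixed area, \eqref{mainbound} remains true if $n$ is
only an upper bound for the order, and $S$ is any compact convex set that
contains the frequencies.

(a) Suppose that the rank is $k<n$. Then the first $k+1$ columns are linearly
dependent. This gives an exponential polynomial of order at most $k+1$ that
vanishes at $a_1,\ldots,a_m$. Hence $m\leq k+V/\pi$.

(b) For distinct $a_i$ and distinct $b_j$, the integral \eqref{hciz} equals
\cite{HC,IZ}
\[ \prod_{p=1}^{n-1}p!\cdot
   \frac{\det(e^{a_ib_j})}{\prod_{i<j}(a_j-a_i)(b_j-b_i)} . \]
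Let $\varphi_l(z)$ be the divided difference of $b\mapsto e^{bz}$ at
$b_1,\ldots,b_l$. By row and column operations, the quotient above is the
determinant of the matrix of divided differences
$(\varphi_l[a_1,\ldots,a_k])_{k,l=1}^n$. By continuity, this form of the
formula holds for all $a_i$ and $b_j$.

The functions $\varphi_l$ solve \eqref{ode}. They are linearly independent,
because $\varphi_l(z)=z^{l-1}/(l-1)!+O(z^l)$. If the determinant were zero,
then some nonzero linear combination $f$ of them would satisfy
$f[a_1,\ldots,a_k]=0$ for $k=1,\ldots,n$. It would then vanish at
$a_1,\ldots,a_n$, with multiplicities. This contradicts
$N(f,K)\leq n-1+V/\pi<n$. \qed

\subsection{Proof of Corollary \ref{corseveral}}

A translation changes neither $n$ nor the $\lambda_l$, so we may assume that
$B_R$ is centered at the origin. For a unit vector $\zeta$, put
$f_\zeta(t)=f(t\zeta)$. By the Lelong-Crofton formula \cite{LG}, the left-hand
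side of \eqref{severalbound} is equal to
\[ \int N(f_\zeta,\{|t|<R\})\,d\mu(\zeta). \]
For almost every $\zeta$, the function $f_\zeta$ is not identically zero. It is
then an exponential polynomial of order at most $n$, with frequencies among the
numbers $\langle\lambda_l,\zeta\rangle$. The perimeter of a convex set is the
integral of its support function, so \eqref{diskbound} gives
\[ N(f_\zeta,\{|t|<R\})\leq n-1+\frac{R}{2\pi}\int_0^{2\pi}
   \max_l\Re\langle\lambda_l,e^{i\theta}\zeta\rangle\,d\theta . \]
We integrate with respect to $\mu$, which is invariant under
$\zeta\mapsto e^{i\theta}\zeta$, and we obtain \eqref{severalbound}. \qed

\end{document}
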